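\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title[Scenery Reconstruction with Jumps and Noise]{Entropy, Self-Location and Scenery Reconstruction for Random Walks with Jumps and Arbitrary Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\pagestyle{plain}

\begin{abstract}
A symmetric random walk with bounded jumps moves on a colouring of the integers and reports the colours it meets through a noisy channel. The noise may be arbitrarily strong, provided that different colours give different output laws. We prove that an aperiodic ergodic colouring can be recovered from one such record, up to shift and reflection, if and only if a walker who knows the colouring can locate itself. We then prove that positive entropy implies this property, with no independence or mixing assumption. Moreover, a typical colouring of positive entropy can be distinguished from every inequivalent colouring. The Fibonacci colouring shows that ergodicity alone is not enough.
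\end{abstract}

\maketitle

\section{Introduction}

A scenery is a colouring of $\Z$ with finitely many colours. A random walk on $\Z$ turns it into a sequence of colours, called the record. Such processes have long served as examples in ergodic theory, the best known being the $T,T^{-1}$ process studied by Kalikow \cite{Ka}. In the 1980s den Hollander and Keane, and Benjamini and Kesten, asked how much of the scenery is determined by the record when the steps of the walk are hidden. There are two forms of the problem: to distinguish two given sceneries, and to reconstruct an unknown one.

Benjamini and Kesten \cite{BK} showed that two independent i.i.d.\ sceneries can almost surely be distinguished. Lindenstrauss \cite{Li} constructed sceneries that cannot be distinguished although they are not shifts or reflections of each other. Matzinger \cite{M1,M2} proved that a uniform i.i.d.\ scenery can be reconstructed from the record of a simple random walk, even with two colours.

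Reconstruction becomes much harder when the walk can jump or the record contains errors. L\"owe, Matzinger and Merkl \cite{LMM} allowed bounded jumps when there are more colours than possible steps, and Lember and Matzinger treated two colours (see \cite[Theorem 3.3]{HS}). Matzinger and Rolles \cite{MR} allowed reading errors of sufficiently small probability. In all these works the scenery is i.i.d. L\"owe and Matzinger \cite{LM} handled a class of correlated three-colour sceneries, for the simple random walk without errors. In their survey, den Hollander and Steif ask how far reconstruction extends to sceneries that are not i.i.d., such as Gibbs sceneries \cite[Section 4, Question 8]{HS}.

\smallskip

We answer this question for stationary ergodic sceneries and symmetric walks with bounded jumps, at every noise level. We give a necessary and sufficient condition for reconstruction, and we show that positive entropy implies it.

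With jumps and strong noise, no piece of the record can be trusted to be a copy of a piece of the scenery. We therefore work with the law of the record. By a lemma of Sauer--Shelah type, any exponentially large family of words branches freely on a set of sites of positive density. This forces the laws of the records to differ by a polynomially small amount. The main step amplifies the difference. It multiplies a test applied to the past by the same test applied to the future, so that the signals of many blocks add up, while their noises are orthogonal. Finitely many rounds give a test that succeeds with probability bounded away from zero.

\smallskip

Let $A$ be a finite set of colours and $\Sigma$ a finite set of signals. We assume throughout:
\begin{itemize}
\item[(H1)] $(S_n)$ is a random walk on $\Z$ whose step law $p$ is symmetric and has a finite support that generates $\Z$;
\item[(H2)] $\kappa(a,\cdot)$, $a\in A$, are pairwise distinct probability vectors on $\Sigma$.
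\end{itemize}
Given a scenery $\xi\in A^{\Z}$ and the walk, the \emph{record} $\chi=(\chi_0,\chi_1,\dots)$ consists of independent signals, $\chi_n$ having law $\kappa(\xi(S_n),\cdot)$. Two sceneries are \emph{equivalent} if one is the composition of the other with an isometry of $\Z$. They are \emph{distinguishable} if the laws of their records are mutually singular, whatever the two starting points are.

\medskip
\noindent{\bf Main Theorem.} {\it Assume {\rm(H1)} and {\rm(H2)}. There is a Borel map $\Phi$ from records to sceneries with the following property. If $\mu$ is an ergodic shift-invariant probability measure on $A^{\Z}$ with
\[ h(\mu)>0, \]
then for $\mu$-almost every $\xi$
\begin{itemize}
\item[(i)] $\xi$ is distinguishable from every scenery that is not equivalent to it;
\item[(ii)] $\Phi(\chi)$ is almost surely equivalent to $\xi$.
\end{itemize}
For an arbitrary non-atomic ergodic $\mu$, a map satisfying {\rm(ii)} exists if and only if $\mu$-almost every scenery is self-locating. This fails for the Fibonacci scenery.}
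\medskip

Roughly, $\xi$ is \emph{self-locating} if an observer who knows $\xi$, and gives equal weight to all starting points, gets a proper posterior distribution for the starting point from the record. The definition is in Section 2. In (i) the second scenery is arbitrary and may depend on $\xi$. In particular every change of finitely many colours can be detected. The detection of a single defect is a problem of Kesten \cite{Ke}, solved in \cite{M2} for the uniform two-colour scenery and the simple random walk.

\medskip
\noindent{\bf Corollary.} {\it Let $A=\Sigma=\{0,1\}$, and let each observation be flipped independently with a fixed probability different from $1/2$. For every walk satisfying {\rm(H1)}, statements {\rm(i)} and {\rm(ii)} hold for all non-constant i.i.d.\ sceneries and for all ergodic Gibbs sceneries with absolutely summable interaction.}
\medskip

For further background we refer to \cite{HS}. Dekking and Liardet \cite{DL} showed that for symmetric nearest neighbour walks the law of the record determines the symmetrized law of a stationary scenery. Austin \cite{Au} studied the entropy of the scenery as an isomorphism invariant when the steps are observed too. Unbounded jumps are considered in \cite{HMM}. Our proof uses both the symmetry and the boundedness of the steps, and we make no claim for other walks. The idea of first testing whether the walk is back at a known place is that of Matzinger's localization test \cite{M2}; our test is built differently.

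\smallskip

Section 2 contains the definitions and the four theorems that make up the Main Theorem. Section 3 collects basic lemmas, some of which are proved in Appendix A. Sections 4 to 7 prove the four theorems in order.

\section{Statement of Results}
We first fix the notation, and then state the results.

\subsection{Sceneries and Records}
Put $q=|A|$. Let $R$ be the largest possible step, $p_s$ the $s$-fold convolution of $p$, and $\varphi(\vartheta)=\sum_xp(x)\cos x\vartheta$. The walk is recurrent and has period $1$ or $2$. We write $\sigma$ for the shift of sceneries, $(\sigma\xi)(x)=\xi(x+1)$, and $\theta$ for the shift of records.

Let $Q^\xi_x$ be the law of the record when $S_0=x$. We use the same symbol for the joint law with the walk, and $\E^\xi_x$ for the expectation. Given $S_0,\dots,S_n$ and $\chi_0,\dots,\chi_{n-1}$, the sequence $\theta^n\chi$ has law $Q^\xi_{S_n}$. The same is true at stopping times.

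We sometimes extend the walk and the record to negative times, using an independent walk from $S_0$, and put $\check\chi=(\chi_0,\chi_{-1},\dots)$. Given $S_0$, the sequences $(\chi_n)_{n\ge1}$ and $(\chi_{-n})_{n\ge1}$ are independent and have the same law. Since $p$ is symmetric, the extended walk has i.i.d.\ increments. The total variation norm of a signed measure, that is, its $\ell^1$ norm in the discrete case, is denoted by $\|\cdot\|$.

\subsection{Self-Locating Sceneries and Separated Words}
The infinite measure
\[ \Lambda^\xi=\sum_{x\in\Z}Q^\xi_x \]
is $\theta$-invariant. Two sceneries $\xi,\eta$ are distinguishable exactly when $\Lambda^\xi\perp\Lambda^\eta$.

\begin{de}
A scenery $\xi$ is \emph{self-locating} if $\Lambda^\xi$ is $\sigma$-finite. It is \emph{asymmetric} if $(\xi(x))_{x\ge0}$ is not eventually periodic, and there is no $e\in\Z$ such that $\xi(e-x)=\xi(x)$ for all but finitely many $x$.
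\end{de}

For a self-locating scenery, $x\mapsto dQ^\xi_x/d\Lambda^\xi(\chi)$ is the posterior distribution mentioned in the introduction.

We identify a word $W$ of length $|W|$ with the periodic scenery that repeats it. Put
\[ t(n)=2\lceil n^2/(\log n)^6\rceil . \]

\begin{de}
A word $W\in A^n$ is \emph{separated from} a word $U$ if there is an event $\mathcal E$, determined by the first $t(n)/2$ signals, such that $Q^W_x(\mathcal E)\ge1/2$ for some $x$ and $Q^U_y(\mathcal E)\le n^{-10}$ for all $y$.
\end{de}

\subsection{Main Result}
The first theorem concerns finite words and involves no measure on sceneries.

\begin{thm}\label{T1}
Uniformly over words $U$ with $n\le|U|\le n(\log n)^{10}$, the number of words $W\in A^n$ that are not separated from $U$ is at most $e^{o(n)}$.
\end{thm}

Entropy enters through the second theorem.

\begin{thm}\label{T2}
If $\mu$ is ergodic and $h(\mu)>0$, then $\mu$-almost every scenery is self-locating.
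\end{thm}

The third theorem solves the distinguishing problem for self-locating sceneries.

\begin{thm}\label{T3}
A self-locating asymmetric scenery is distinguishable from every scenery that is not equivalent to it.
\end{thm}

We say that a Borel map $\Phi$ \emph{reconstructs} $\mu$ if $\Phi(\chi)$ is equivalent to $\xi$ for $\mu$-almost every $\xi$ and $Q^\xi_0$-almost every $\chi$.

\begin{thm}\label{T4}
A non-atomic ergodic measure $\mu$ can be reconstructed if and only if $\mu$-almost every scenery is self-locating. One Borel map, depending only on $p$ and $\kappa$, reconstructs all such measures.
\end{thm}

Finally, let $\alpha_0=(\sqrt5-1)/2$. The \emph{Fibonacci scenery} has $\xi(x)=1$ if $\dist(z+x\alpha_0,\Z)<\alpha_0/2$ and $\xi(x)=0$ otherwise, where $z$ is uniform in $[0,1)$. Its law is non-atomic and ergodic.

\begin{prop}\label{fib}
The Fibonacci scenery is almost surely not self-locating.
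\end{prop}

An ergodic measure of positive entropy is non-atomic. So these statements and Lemma \ref{asym} give the Main Theorem. The measures in the Corollary have positive entropy.

\section{Basic Concepts and Lemmas on Random Walks and Records}
Constants $c,C>0$ depend only on $p$ and $\kappa$ and may change from line to line. When a large integer $n$ is given, we put $L=\log n$. A quantity is \emph{negligible}, written $\negl$, if it is $O(n^{-k})$ for every $k$. We write $a\lesssim b$ if $a\le n^{o(1)}b$. Both notions are uniform in the words and sites involved.

\subsection{Estimates for the walk}
The next two lemmas are proved in Appendix A.

\begin{lem}\label{walk}
Let $s\ge1$ and let $t$ be a large even integer.
\begin{itemize}
\item[(W1)] $\PP(\max_{i\le s}|S_i-S_0|\ge u)\le2\exp(-u^2/(2R^2s))$.
\item[(W2)] $p_s(x)\le C/\sqrt s$. Also $\sum_{i\in\Z}p_s(x+ik)\le C/\sqrt s$ for integers $k\ge\sqrt s$.
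\item[(W3)] A walk started at $x$ fails to visit $y$ by time $s$ with probability at most $C|x-y|/\sqrt s$.
\item[(W4)] Let $d$ be even. Then $\sum_x|p_t(x+d)-p_t(x)|\le C|d|/\sqrt t$. If $|d|\le\sqrt t$ and $s\in[t,13t]$ is a multiple of the period, then $p_s(d)\ge c/\sqrt t$.
\end{itemize}
\end{lem}

\begin{lem}\label{rank}
Let $t\le n^2$ and let $J$ be an interval of length at most $3L^3\sqrt t$. There is a subspace of $\ell^1(\Z)$ of dimension at most $3L^5$ from which each $p_t(\cdot-y)$, $y\in J$, has negligible distance.
\end{lem}

\subsection{Comparison of two words}
For a word $W$ put
\[ M_W=\sum_{0\le x<|W|}Q^W_x . \]
This measure is $\theta$-invariant and has mass $|W|$. Its marginal on the first $t$ signals is denoted by $M^t_W$.

\begin{lem}\label{sep}
Let $T=t(n)$. If $W\in A^n$ is separated from $U\in A^n$, then $\|M^T_W-M^T_U\|\gtrsim n$.
\end{lem}

\begin{proof}
Take $\mathcal E$ and $x$ from the definition, and put $\mathcal E'=\bigcup_{0\le i\le T/2}\theta^{-i}\mathcal E$. Then $M_U(\mathcal E')\le nTn^{-10}$. By (W3), $Q^W_y(\mathcal E')\ge1/4$ whenever $|y-x|\le c\sqrt T$. Hence $M_W(\mathcal E')\ge c\sqrt T\gtrsim n$.
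\end{proof}

The following lemma turns a difference of means into a difference in total variation. It requires a bound on the fluctuations under $U$ only.

\begin{lem}\label{comp}
Let $T=t(n)$, and suppose that $W\in A^n$ is not separated from $U$. Let $F$ be a function of the first $d$ signals, let $sK+d\le T/2$, and put
\[ X_k=\sum_{0\le i<k}F\circ\theta^{si},\qquad X^*=\max_{k\le K}|X_k| . \]
Suppose that $\lambda\ge\lceil d/s\rceil\|F\|_\infty$ and $\sup_y\E^U_yX^*\le\lambda/2$. Then
\begin{itemize}
\item[(a)] $K|M_W(F)|\lesssim n\lambda$;
\item[(b)] if $|U|=n$, then $K|M_W(F)-M_U(F)|\lesssim\lambda\,(\|M^T_W-M^T_U\|+\negl)$.
\end{itemize}
\end{lem}

\begin{proof}
For any scenery, any $a\ge\lambda$ and any integer $r\ge1$,
\begin{equation}\label{tail}
\sup_xQ_x(X^*>a)\le\tfrac12\quad\Longrightarrow\quad\sup_xQ_x(X^*>2ra)\le2^{-r}.
\end{equation}
Indeed, let $k_1$ be the first $k$ with $|X_k|>a$, and put $k_2=k_1-1+\lceil d/s\rceil$. Then $k_1$ is determined by the signals before time $sk_2$, and $|X_k|\le2a$ for $k\le k_2$. Now use the Markov property at time $sk_2$ and induction on $r$.

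Take $r=\lceil L^2\rceil$. By Markov's inequality and \eqref{tail}, the event $\{X^*>2r\lambda\}$ has probability at most $2^{-r}\le n^{-10}$ under every $Q^U_y$. Since $W$ is not separated from $U$, it has probability less than $1/2$ under every $Q^W_x$. By \eqref{tail} again, $|X_K|\le4r^2\lambda$ outside an event of probability $2^{-r}$, for both words and all starting points. We always have $|X_K|\le n^2\lambda$. Finally $M_W(X_K)=KM_W(F)$, and likewise for $U$. Truncating $X_K$ at $\pm4r^2\lambda$ gives (a) and (b).
\end{proof}

\subsection{Self-locating and asymmetric sceneries}
The proofs of the next two lemmas are also in Appendix A.

\begin{lem}\label{loc}
{\rm(a)} If $Q^\xi_0$ is carried by a countable union of sets of finite $\Lambda^\xi$-measure, then $\xi$ is self-locating.

{\rm(b)} For $a>0$ there are sets $H_a(\xi)$ of records, with $\{(\xi,\chi):\chi\in H_a(\xi)\}$ Borel and $\Lambda^\xi(H_a(\xi))\le1/a$, such that $\xi$ is self-locating if and only if $Q^\xi_0(H_a(\xi))\to1$ as $a\to0$.
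\end{lem}

\begin{lem}\label{asym}
If $\mu$ is non-atomic and ergodic, then $\mu$-almost every scenery is asymmetric.
\end{lem}

Since $Q^\xi_0=Q^{\sigma^x\xi}_{-x}$, every invariant measure $\mu$ and every Borel family of sets $H(\xi)$ satisfy
\begin{equation}\label{transport}
\int Q^\xi_0\big(H(\sigma^x\xi)\big)\,d\mu(\xi)=\int Q^\xi_{-x}\big(H(\xi)\big)\,d\mu(\xi).
\end{equation}

\section{Proof of Theorem \ref{T1}}
Fix $\varepsilon>0$. For $\gamma>0$ consider the following statement.

\medskip
\noindent$\mathcal P(\gamma)$: \ {\it every $\ell^1$ ball of radius $n^{1-\gamma}$ contains $M^{t(n)}_W$ for at most $e^{(\varepsilon+o(1))n}$ words $W\in A^n$, uniformly over the balls.}
\medskip

We first prove $\mathcal P(\gamma)$ for some large $\gamma$, and then lower $\gamma$ step by step.

\subsection{Branching sets and a combinatorial lemma}
Let $\mathcal F$ be a set of words indexed by a finite interval. Call a set $J$ of sites a \emph{branching set} of $\mathcal F$ if there are words $w^e\in\mathcal F$, $e\in\{0,1\}^J$, with the following property. For $e\ne e'$, the leftmost site where $w^e$ and $w^{e'}$ differ is the leftmost element of $J$ where $e$ and $e'$ differ. Every subset of $J$ is then a branching set, witnessed by the words $w^e$ with $e=0$ off that subset.

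The next lemma is a variant of the Sauer--Shelah lemma \cite{Sa,Sh} and of its extension to larger alphabets \cite{KM}. For two letters, branching sets are the order-shattered sets of Anstee, R\'onyai and Sali \cite{ARS}, who also related them to standard monomials. That relation lies behind Lemma \ref{far}.

\begin{lem}\label{branch}
We have $|\mathcal F|\le\sum_J(q-1)^{|J|}$, the sum being over the branching sets of $\mathcal F$. Hence there is $\alpha=\alpha(\varepsilon,q)>0$ such that every $\mathcal F\subset A^k$ with $|\mathcal F|>e^{\varepsilon k}$ has a branching set of size at least $\alpha k$.
\end{lem}

\begin{proof}
Use induction on the length. Let $\mathcal F_a$ consist of the words of $\mathcal F$ that begin with $a$, with that letter removed. Let $n_J$ be the number of $a$ for which $J$ is a branching set of $\mathcal F_a$. By induction $|\mathcal F|\le\sum_Jn_J(q-1)^{|J|}$. If $n_J\ge1$, then $J$ is a branching set of $\mathcal F$. If $n_J\ge2$, so is $J$ together with the first site. Since $n_J\le1+(q-1)$, the inequality follows. For the last statement choose $\alpha$ so small that $\sum_{i<\alpha k}\binom kiq^i\le e^{\varepsilon k}$ for all $k$.
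\end{proof}

By (H2) there is $f:\Sigma\to[0,1]$ such that $u(a)=\sum_b\kappa(a,b)f(b)$ is injective on $A$. For $\ell\ge1$, a scenery $w$ and a site $y$, define a vector $\Gamma_y(w)$ in the Euclidean space $\R^{2^\ell}$ by
\[ \Gamma_y(w)_I=\E^w_y\prod_{i\in I}f(\chi_i)=\E^w_y\prod_{i\in I}u(w(S_i)),\qquad I\subset\{1,\dots,\ell\}. \]
Put $k=R\ell$. For $-R<y\le0$ this vector depends only on the restriction of $w$ to $[-2k,k]$.

\begin{lem}\label{far}
There is $\beta=\beta(p,\kappa)>0$ with the following property. Let $E\subset\R^{2^\ell}$ be a subspace of dimension at most $2^{\alpha\ell-1}$. Let $\mathcal F$ be a set of words on $[-2k,k]$ that agree on $[-2k,0]$. If $\dist(\Gamma_y(w),E)<\beta^\ell$ for all $w\in\mathcal F$ and all $-R<y\le0$, then $|\mathcal F|\le e^{\varepsilon k}$.
\end{lem}

\begin{proof}
Suppose that $|\mathcal F|>e^{\varepsilon k}$. Lemma \ref{branch} gives a branching set in $[1,k]$ of size at least $\alpha k$. Passing to a residue class modulo $R$, we obtain a branching set $y+RI_0$, where $-R<y\le0$, $I_0\subset\{1,\dots,\ell\}$ and $|I_0|\ge\alpha\ell$.

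For $I\subset I_0$ put $J=y+RI$, and define an iterated divided difference of a function $F$ on $\mathcal F$ by
\[ \Delta_IF=\sum_{e\in\{0,1\}^J}F(w^e)\prod_{j\in J}\big(u(w^e(j))-u(w^{e^j}(j))\big)^{-1}. \]
Here $e^j$ is $e$ with the bit at $j$ changed. The absolute values of the coefficients sum to at most $C^\ell$.

Let $i=\max I$ and $j=y+Ri$, and let $F$ depend only on sites to the left of $j$. Changing the bit at $j$ changes the sign of the factor with index $j$, and changes neither the other factors nor $F(w^e)$. Therefore
\begin{equation}\label{dd}
\Delta_IF=0,\qquad\Delta_I\big(F\cdot u(w(j))\big)=\Delta_{I\setminus\{i\}}F .
\end{equation}

Write $I'\prec I$ if the largest element of the symmetric difference lies in $I$. This is a linear order. Let $I'\preceq I$, fix a path with $S_0=y$, and consider the function $\prod_{i'\in I'}u(w(S_{i'}))$ of $w$. Since $S_{i'}\le y+Ri'$ and $I'\subset[1,i]$, all factors with $i'\ne i$ involve sites to the left of $j$. By \eqref{dd}, $\Delta_I$ annihilates this function unless $i\in I'$ and $S_i=j$. In that case we may remove $i$ from both $I$ and $I'$. Repeating the argument and averaging over paths, we get
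\[ \Delta_I\Gamma_y(\cdot)_{I'}=0\quad\text{if }I'\prec I,\qquad\Delta_I\Gamma_y(\cdot)_I=p(R)^{\max I}, \]
with $\max\emptyset=0$.

So the matrix $(\Delta_I\Gamma_y(\cdot)_{I'})_{I,I'\subset I_0}$, of size $D=2^{|I_0|}\le2^\ell$, is triangular, and its determinant is at least $p(R)^{\ell D}$. Its singular values are at most $DC^\ell$. Put $\eta=\max_{w\in\mathcal F}\dist(\Gamma_y(w),E)$. The rows lie within $C^\ell\eta$ of a subspace of dimension at most $D/2$, so $D/2$ of the singular values are at most $DC^\ell\eta$. Hence $p(R)^{2\ell}\le D^2C^{2\ell}\eta$. This contradicts the hypothesis if $\beta=p(R)^2/(4C^2)$.
\end{proof}

\begin{prop}\label{start}
$\mathcal P(\gamma)$ holds for all large $\gamma$.
\end{prop}

\begin{proof}
Take $\ell=\lceil\alpha^{-1}\log_2(2n)\rceil$. Fix a word $U\in A^n$ whose measure lies in the given ball, and let $E$ be the span of the vectors $\Gamma_y(U)$. Then $\dim E\le n\le2^{\alpha\ell-1}$. Since the past and the future are independent and identically distributed given the present position,
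\[ \sum_{0\le y<n}\Gamma_y(W)_I\,\Gamma_y(W)_{I'}=M_W\Big(\prod_{i\in I}f(\chi_{\ell-i})\prod_{i\in I'}f(\chi_{\ell+i})\Big). \]
If the measure of $W$ also lies in the ball, these numbers differ from the corresponding ones for $U$ by at most $2n^{1-\gamma}$. So every unit vector $v\perp E$ satisfies $\sum_y\langle v,\Gamma_y(W)\rangle^2\le2^{\ell+1}n^{1-\gamma}$. As $\ell=O(\log n)$, for large $\gamma$ we obtain $\dist(\Gamma_y(W),E)<\beta^\ell$ for all $y$.

Now read $W$ from left to right. After the first $3k$ letters, Lemma \ref{far} leaves at most $e^{\varepsilon k}$ choices for each further group of $k$ letters. Thus there are at most $q^{4k}e^{\varepsilon n}$ such words.
\end{proof}

\subsection{Amplification}

\begin{prop}\label{amp}
Assume $\mathcal P(\gamma)$, and let $n\le|U|\le nL^{10}$ and $T=t(n)$. There is a set of at most $e^{(\varepsilon+o(1))n}$ exceptional words such that the following holds. If $W\in A^n$ is neither exceptional nor separated from $U$, then
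\begin{itemize}
\item[(a)] $n^{1/400-\gamma}\lesssim1$;
\item[(b)] if $|U|=n$, then $\|M^T_W-M^T_U\|\gtrsim n^{1-\gamma+1/400}$.
\end{itemize}
\end{prop}

\begin{proof}
Put
\[ B=\lceil\sqrt n\,L^{30}\rceil,\quad m=\lfloor n/B\rfloor,\quad t=t(B),\quad K=\lfloor T/(48t)\rfloor, \]
\[ \delta=n^{-1/200},\qquad N=\lceil\delta^{-12}\rceil . \]
Up to factors $n^{o(1)}$, the numbers $B,m,\sqrt t$ equal $\sqrt n$, and $K,|U|$ equal $n$. More precisely, $B/L^3\le\sqrt t\le12B/L^3$.

Call the time interval $[3ti,3t(i+1)]$ the $i$-th \emph{slot}. Its \emph{reading} is the middle third of its signals,
\[ \omega_i=(\chi_{3ti+t},\dots,\chi_{3ti+2t-1})\in\Sigma^t . \]
For a word $V$ let $c^V_y$ be the law of $\omega_0$ under $Q^V_y$. By stationarity $\sum_{0\le y<|V|}c^V_y=M^t_V$. Put $\nu=M^t_U$. The proof has five steps.

\medskip\noindent{\it Step 1. The laws produced by $U$ lie near a small subspace.}
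Put
\[ \nu_{y,z}(\omega)=Q^U_y(\omega_0=\omega,\ S_{3t}=z). \]
Splitting the slot into thirds gives
\[ \nu_{y,z}(\omega)=\sum_{y',z'}p_t(y'-y)\,Q^U_{y'}\big((\chi_0,\dots,\chi_{t-1})=\omega,\ S_t=z'\big)\,p_t(z'-z). \]
So $\nu_{y,z}$ is the image of the pair $(p_t(\cdot-y),p_t(\cdot-z))$ under a bilinear map $\ell^1\times\ell^1\to\ell^1$ of norm at most one. If $|z-y|>B$, then $\|\nu_{y,z}\|$ is negligible by (W1). Cover one period of $U$ by intervals of length $B$, and apply Lemma \ref{rank} to the concentric intervals of length $3B$. We obtain a subspace $E_*\subset\ell^1(\Sigma^t)$ such that
\begin{equation}\label{estar}
\dim E_*\le CL^{10}|U|/B\le CBL^{-40},\qquad\dist(\nu_{y,z},E_*)=\negl\ \text{ for all }y,z .
\end{equation}

\medskip\noindent{\it Step 2. Most words have many fresh blocks.}
For $0\le j<m$ let $I_j=[jB,(j+1)B)$, and let $W_j\in A^B$ be the restriction of $W$ to $I_j$. The \emph{margin} consists of the sites modulo $n$ that lie in $[mB,n)$ or within distance $B/L$ of one of $0,B,\dots,mB$. It has $o(n)$ sites. Let $W^{(j)}$ be obtained from $W$ by giving one fixed colour to all sites outside $I_j$ and the margin, and put
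\[ b_j=\sum_{y\in I_j}c_y^{W^{(j)}} . \]

By (W1), the walk moves less than $B/(3L)$ in $2t$ steps, except with negligible probability. This has two consequences. First,
\begin{equation}\label{bj}
\Big\|b_j-\sum_{y\in I_j}c^W_y\Big\|=\negl .
\end{equation}
Second, $b_j-M^t_{W_j}=\sum_{y\in I_j}(c_y^{W^{(j)}}-c_y^{W_j})$ is determined by the letters in the margin, up to a negligible error. Indeed, the terms with $y$ farther than $B/(2L)$ from both ends of $I_j$ are negligible, and from the other sites the walk sees only letters of the margin.

Put $\varrho=B^{1-\gamma}/4$. We define fresh indices $j$, and functions $g_j$ for them, from left to right. Let $E_j$ be the span of $E_*$ and of the signed measures $g_i\nu$ with $i<j$ fresh. Call $j$ \emph{fresh} if the $\ell^1$ distance from $b_j$ to $E_j$ exceeds $\varrho$. In that case, by duality, we can choose
\begin{equation}\label{gj}
g_j:\Sigma^t\to[-1,1]\quad\text{annihilating }E_j,\qquad b_j(g_j)>\varrho .
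\end{equation}
We make the choice by a fixed rule that depends only on $b_j$ and $E_j$. Then $E_j$ depends only on $U$, the margin and $W_0,\dots,W_{j-1}$. Also
\begin{equation}\label{orth}
\nu(g_ig_j)=0\quad\text{for distinct fresh }i,j .
\end{equation}

Fix the margin and $W_0,\dots,W_{j-1}$. The ball of radius $2B$ in $E_j$ has a $\varrho$-net of size at most $(1+4B/\varrho)^{\dim E_j}$. This is $e^{o(B)}$, by \eqref{estar} and because $m\le BL^{-60}$. If $j$ is not fresh, then $b_j$ is within $2\varrho$ of the net. So $M^t_{W_j}$ lies in one of $e^{o(B)}$ given balls of radius $2\varrho+\negl\le B^{1-\gamma}$. By $\mathcal P(\gamma)$, at most $e^{(\varepsilon+o(1))B}$ choices of $W_j$ make $j$ not fresh.

Call $W$ \emph{exceptional} if it has fewer than $m/L$ fresh indices. We count these words by choosing the margin, then the set of fresh indices, then the blocks in order. Their number is at most
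\[ e^{o(n)}\,2^m\,q^{Bm/L}\,e^{(\varepsilon+o(1))Bm}\le e^{(\varepsilon+o(1))n}. \]
From now on $W$ is a fixed word that is neither exceptional nor separated from $U$.

\medskip\noindent{\it Step 3. The test statistic and its mean under $W$.}
We would like to use the sum over $j$ of $g_j(\text{past})\,g_j(\text{future})$. However, its variance may be large because of readings that are characteristic of a few sites of $U$. We first introduce a cutoff to control them.

For $0\le y<|U|$ put
\[ \Omega_y=\{\omega:\ c^U_y(\omega)>\delta n^{-1/2}\nu(\omega)\},\qquad\text{so that}\quad\nu(\Omega_y)\le\sqrt n/\delta . \]
By (W2), every function $F\ge0$ of the record satisfies
\begin{equation}\label{green}
\sum_{1\le k<K}\E^U_x\big(F\circ\theta^{12tk}\big)\le C\sqrt{K/t}\;M_U(F)\lesssim M_U(F)\quad\text{for all }x .
\end{equation}
Apply Lemma \ref{comp}(a) to the indicator of $\{(\chi_0,\dots,\chi_{t-1})\in\Omega_y\}$, with $s=12t$. By \eqref{green} we may take $\lambda\lesssim\sqrt n/\delta$. This gives
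\begin{equation}\label{mass}
M^t_W(\Omega_y)\lesssim\sqrt n/\delta .
\end{equation}

Let $J_j$ be the set of sites within distance $NB$ of $I_j$. Say that $y$ is \emph{rare at} $j$ if
\[ \sum_{z\in J_j}Q^W_z\big((\chi_0,\dots,\chi_{t-1})\in\Omega_y\big)\le\sqrt n\,N^{-2}. \]
The intervals $J_j$ cover each residue modulo $n$ at most $CN$ times. So by \eqref{mass},
\begin{equation}\label{few}
\#\{j:\ y\text{ is not rare at }j\}\lesssim N^3/\delta\quad\text{for every }y .
\end{equation}
Define
\[ Z_y=\#\{0\le i<N:\ \omega_{4i+1}\in\Omega_y\},\qquad\mathcal C_j=\{Z_y<L\text{ for all }y\text{ rare at }j\}. \]

\medskip\noindent{\bf Claim 1.} For $x\in I_j$, the complement of $\mathcal C_j$ has negligible $Q^W_x$-probability.

\begin{proof}[Proof of Claim 1]
By (W1) the walk stays within $NB/2$ of $x$ until time $12tN$, except with negligible probability. Let $y$ be rare at $j$. If a slot starts within $NB/2$ of $x$, then by (W1) and (W2) its reading lies in $\Omega_y$ with conditional probability at most $Ct^{-1/2}\sqrt n\,N^{-2}+\negl\le N^{-3/2}$. So the probability that at least $L$ of the $N$ slots start there and have their reading in $\Omega_y$ is at most $(N\cdot N^{-3/2})^{L}$. This stays negligible after summing over $y$.
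\end{proof}

For fresh $j$ put $h_j=g_j(\omega_0)1_{\mathcal C_j}$, a function of $\chi_1,\dots,\chi_{12tN}$. On two-sided records define
\[ G=\sum_{j\text{ fresh}}h_j(\check\chi)\,h_j(\chi). \]
Let $F$ be $G$ with its centre moved from time $0$ to time $12tN$. Then $F$ is a function of the first $d=24tN+1$ signals, and $|F|\le m$. By stationarity, and by the independence of the past and the future,
\[ M_W(F)=\sum_{j\text{ fresh}}\ \sum_{0\le x<n}(\E^W_xh_j)^2\ge\sum_{j\text{ fresh}}\frac1B\Big(\sum_{x\in I_j}\E^W_xh_j\Big)^2 . \]
By Claim 1, \eqref{bj} and \eqref{gj}, each inner sum is at least $\varrho/2$. Hence
\begin{equation}\label{signal}
M_W(F)\ge\frac{m\varrho^2}{4LB}\gtrsim n^{1-\gamma}.
\end{equation}

\medskip\noindent{\it Step 4. The second moment under $U$.}
We show that
\begin{equation}\label{noise}
M_U(F^2)=\sum_{0\le y<|U|}\E^U_yG^2\lesssim\delta n^2 .
\end{equation}
This improves the trivial bound $|U|m^2$ by the factor $\delta$.

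\medskip\noindent{\bf Claim 2.} $Q^U_y(\omega_0\in\Omega_y,\ Z_y<L)\le C\delta$ for every $y$.

\begin{proof}[Proof of Claim 2]
We may assume that $c^U_y(\Omega_y)>\delta$. By (W4), $c^U_z(\Omega_y)\ge\delta/2$ whenever $z-y$ is even and $|z-y|\le c\delta\sqrt t$.

We run a sequence of trials, the first starting at time $0$. A trial starts when the walk is at $y$. It uses the first slot with index $1$ modulo $4$ that begins at least $t$ steps later, and so at most $13t$ steps later. It succeeds if the reading of this slot lies in $\Omega_y$, and it ends when the slot ends. The next trial starts at the next visit to $y$. If the period is $2$, then visits to $y$ and beginnings of slots both occur at even times. So (W4) shows that each trial succeeds with conditional probability at least $c\delta^2$.

A trial lasts at most $16t$ steps and ends at mean distance at most $C\sqrt t$ from $y$. By (W3), the wait for the next trial exceeds $\delta^{-8}t$ with probability at most $C\delta^4$. Hence the first $\lceil\delta^{-3}\rceil$ trials end before time $12tN$, except with probability $C\delta$. In that case their successes are counted by $Z_y$. The number of successes dominates a binomial variable of mean at least $c/\delta$. By Chebyshev's inequality it is less than $L$ with probability at most $C\delta$.
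\end{proof}

Call a two-sided record \emph{quiet} if $Z_z(\chi)<L$ and $Z_z(\check\chi)<L$ for all $z$. We split the term with index $y$ in \eqref{noise} into three parts.

If the record is not quiet, then $|G|\lesssim N^3/\delta$ by \eqref{few}. These records contribute $\lesssim|U|N^6\delta^{-2}\lesssim n^{1.37}$ in total.

Quiet records with $\omega_0\in\Omega_y$ contribute at most $C\delta m^2|U|\lesssim\delta n^2$, by Claim 2.

On quiet records $G=G_0(\omega_0(\check\chi),\omega_0(\chi))$, where $G_0(\omega',\omega)=\sum_jg_j(\omega')g_j(\omega)$. So quiet records with $\omega_0\notin\Omega_y$ contribute at most
\begin{align*}
\sum_y\sum_{\omega'}\sum_{\omega\notin\Omega_y}G_0(\omega',\omega)^2c^U_y(\omega')c^U_y(\omega)
&\le\delta n^{-1/2}\sum_{\omega',\omega}G_0(\omega',\omega)^2\nu(\omega')\nu(\omega)\\
&=\delta n^{-1/2}\sum_{i,j}\nu(g_ig_j)^2 .
\end{align*}
By \eqref{orth} this is at most $\delta n^{-1/2}m|U|^2\lesssim\delta n^2$. This proves \eqref{noise}.

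\medskip\noindent{\it Step 5. Summation over time.}
Put $F_k=F\circ\theta^{12tk}$. In $F_k$ the functions $g_j$ are applied to signals inside the slots $4(N+k)$ and $4(N+k)-1$. The cutoffs use only slots with index $1$ or $2$ modulo $4$. So for $k'\ne k$,
\[ F_kF_{k'}=\sum_{j\text{ fresh}}g_j(\omega_{4(N+k)})\,Y_j , \]
where $|Y_j|\le m$ and $Y_j$ does not depend on the signals inside slot $4(N+k)$. Condition on the walk and the signals outside this slot, and on the positions $y,z$ at its ends. The reading of the slot then has law $\nu_{y,z}/p_{3t}(z-y)$. Therefore
\[ |\E^U_xF_kF_{k'}|\le m^2\max_{j,y}\sum_z|\nu_{y,z}(g_j)|=\negl , \]
by \eqref{estar} and \eqref{gj}, since only $O(t)$ values of $z$ occur. In the same way $M_U(F)=\negl$.

Every interval $[0,k)$ with $k\le K$ is a union of at most $CL$ dyadic intervals, and every index lies in at most $CL$ dyadic subintervals of $[0,K)$. As in the Rademacher--Menshov inequality, the Cauchy--Schwarz inequality gives
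\[ \E^U_x\max_{k\le K}\Big(\sum_{i<k}F_i\Big)^2\le CL^2\sum_{k<K}\E^U_xF_k^2+\negl\lesssim m^2+M_U(F^2)\lesssim\delta n^2 , \]
where we used \eqref{green} and \eqref{noise}. Moreover $\lceil d/(12t)\rceil\|F\|_\infty\lesssim n^{0.56}$ and $12tK+d\le T/2$. So Lemma \ref{comp} applies to $F$ with $s=12t$ and some $\lambda\lesssim\sqrt\delta\,n=n^{1-1/400}$. By \eqref{signal}, $KM_W(F)\gtrsim n^{2-\gamma}$. The two parts of Lemma \ref{comp} now give (a) and (b).
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
We claim that $\mathcal P(\gamma)$ implies $\mathcal P(\gamma-1/1000)$ when $\gamma\ge1/500$. Take a ball of radius $n^{1-\gamma+1/1000}$, and let $U,W\in A^n$ have their measures in it. Then
\[ \|M^T_W-M^T_U\|\le2n^{1-\gamma+1/1000}\le2n^{1-1/1000}. \]
For large $n$, Lemma \ref{sep} shows that $W$ is not separated from $U$. The conclusion of Proposition \ref{amp}(b) fails for $W$, so $W$ is exceptional for $U$. This proves the claim.

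Starting from Proposition \ref{start}, we reach $\mathcal P(\gamma)$ for some $0<\gamma<1/500$ in finitely many steps. For this $\gamma$ the conclusion of Proposition \ref{amp}(a) fails when $n$ is large. So for every $U$ with $n\le|U|\le nL^{10}$, all words that are not separated from $U$ are exceptional. There are at most $e^{(\varepsilon+o(1))n}$ of them, and $\varepsilon>0$ was arbitrary.
\hfill$\square$

\section{Proof of Theorem \ref{T2}}
At every dyadic scale we build a test that the record passes from the origin and fails from distant starting points.

Let $n=2^k$ with $k$ large, and put $T=t(n)$ and $b=\lceil n/k\rceil$. Let $W$ be the restriction of $\xi$ to $[0,n)$. Let $V$ consist of the last $b$ letters of $W$ followed by its first $b$ letters. Form the concatenations
\[ U^-=\xi|_{[-4nk^5,0)}\,V,\qquad U^+=\xi|_{[n,4nk^5]}\,V . \]
Their lengths lie between $n$ and $nL^{10}$.

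\medskip\noindent{\it Step 1. Almost surely, $W$ is separated from $U^-$ and from $U^+$ for all large $k$.}

Condition on $\xi|_{(-\infty,0)}$. There are $q^{2b}=e^{o(n)}$ possible words $V$. So by Theorem \ref{T1}, the words $W$ that are not separated from their own $U^-$ lie in a set of size $e^{o(n)}$ determined by $\xi|_{(-\infty,0)}$. Write $h=h(\mu)$. The event that $W$ lies in this set and has conditional probability at most $e^{-hn/2}$ has probability at most $e^{o(n)-hn/2}$. By the Borel--Cantelli lemma it occurs for only finitely many $k$.

On the other hand, $-\log\mu(W\mid\xi|_{(-\infty,0)})$ is a Birkhoff sum of the function $-\log\mu(\xi(0)\mid\xi|_{(-\infty,0)})$, whose mean is $h$. So it equals $(h+o(1))n$ almost surely. This proves the statement for $U^-$. For $U^+$ we condition on $\xi|_{[n,\infty)}$ and use the function $-\log\mu(\xi(0)\mid\xi|_{(0,\infty)})$, whose mean is also $h$.

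\medskip\noindent{\it Step 2. The test at scale $k$.}

Fix such a $\xi$. Let $\mathcal E^\pm$ and $x^\pm\in[0,n)$ witness that $W$ is separated from $U^\pm$. By (W1), the walk moves less than $b/3$ in $T$ steps, except with negligible probability. If $x^\pm$ were within $b/2$ of $0$ or of $n$, the walk on the periodic scenery $W$ would see only a part of $V$. This would give $Q^W_{x^\pm}(\mathcal E^\pm)\le n^{-10}+\negl$, which is false. So $W$ and $\xi$ agree within distance $b/3$ of $x^\pm$, and $Q^\xi_{x^\pm}(\mathcal E^\pm)\ge1/3$. Put $\tau=n^2k^8$ and
\[ \mathcal H_k=\Big(\bigcup_{0\le i\le\tau}\theta^{-i}\mathcal E^-\Big)\cap\Big(\bigcup_{0\le i\le\tau}\theta^{-i}\mathcal E^+\Big). \]

Start the walk at $0$ and repeat the following $k$ times: wait until the walk is at $x^\pm$, then watch $T$ steps for the event $\mathcal E^\pm$. Each wait begins at mean distance at most $Cn$ from $x^\pm$. By (W3) it exceeds $\tau/(2k)$ with probability at most $Ck^{-7/2}$. Therefore
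\begin{equation}\label{pass}
Q^\xi_0(\mathcal H_k)\ge1-2(2/3)^k-Ck^{-5/2}.
\end{equation}

Now start at $x$ with $nk^5\le|x|\le3nk^5$. By (W1) the walk moves less than $nk^5/2$ in $\tau+T$ steps, except with the negligible probability $2e^{-ck^2}$. It then sees only a part of $U^+$ or only a part of $U^-$. Therefore
\begin{equation}\label{fail}
Q^\xi_x(\mathcal H_k)\le(\tau+1)n^{-10}+\negl\le n^{-7}.
\end{equation}

\medskip\noindent{\it Step 3. Conclusion.}

The ranges $2^kk^5\le|x|\le3\cdot2^kk^5$, $k\ge k_0$, cover all but finitely many sites. By \eqref{fail}, the set $\bigcap_{k\ge k_0}\mathcal H_k$ has finite $\Lambda^\xi$-measure for every large $k_0$. By \eqref{pass}, its $Q^\xi_0$-measure tends to $1$ as $k_0\to\infty$. Lemma \ref{loc}(a) finishes the proof.
\hfill$\square$

\section{Proof of Theorem \ref{T3}}
We use Hopf's ratio ergodic theorem for the path space of the irreducible recurrent chain $(S_n,\chi_n)$; see \cite{Aa}. For a Borel set $H$ of records let $N_n(H)$ be the number of $i<n$ with $\theta^i\chi\in H$. Let $l_n$ be the number of $i<n$ with $S_i=0$. The theorem says that for every scenery $\eta$ and every starting point, almost surely
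\begin{equation}\label{hopf}
N_n(H)/l_n\to\Lambda^\eta(H)\in[0,\infty].
\end{equation}

Let $\xi$ be self-locating and asymmetric, and suppose that $\Lambda^\xi$ and $\Lambda^\eta$ are not mutually singular. We show in four steps that $\eta$ is equivalent to $\xi$.

\medskip\noindent{\it Step 1. $\Lambda^\eta=c_0\Lambda^\xi$ for some $0<c_0<\infty$.}

Suppose that $\Lambda^\xi(H)<\infty=\Lambda^\eta(H)$. By (W2), $\E^\xi_yN_n(H)\le1+C\sqrt n\,\Lambda^\xi(H)$. So $N_n(H)/\sqrt n$ is tight under every $Q^\xi_y$. By (W3), a return time to $0$, truncated at $n$, has mean at most $C\sqrt n$. Hence $\limsup_n\PP(l_n<a\sqrt n)\le Ca$ for all $a>0$. By \eqref{hopf}, $N_n(H)/\sqrt n\to\infty$ in probability under every $Q^\eta_x$. Thus $Q^\eta_x\perp Q^\xi_y$ for all $x,y$, a contradiction.

So every set of finite $\Lambda^\xi$-measure has finite $\Lambda^\eta$-measure. Since $\Lambda^\xi$ is $\sigma$-finite, some set $H_0$ has finite positive measure for both. Let $\Lambda^\xi(H)<\infty$. By \eqref{hopf}, $N_n(H)/N_n(H_0)$ tends to $\Lambda^\xi(H)/\Lambda^\xi(H_0)$ almost everywhere for $\Lambda^\xi$, and to $\Lambda^\eta(H)/\Lambda^\eta(H_0)$ almost everywhere for $\Lambda^\eta$. The two limits are equal, because the measures are not singular.

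\medskip\noindent{\it Step 2. An intertwining operator.}

Let $P$ be convolution with $p$ on $\ell^2(\Z)$. It is self-adjoint, and it is injective because $\varphi$ has finitely many zeros in a period. For $b\in\Sigma$ let $V_b$ and $V'_b$ be multiplication by $\kappa(\xi(\cdot),b)$ and by $\kappa(\eta(\cdot),b)$. For a bounded Borel function $f$ of the record put $v_f(x)=\E^\xi_xf$ and $v'_f(x)=\E^\eta_xf$. Let $\mathcal D$ be the space of those $f$ with $\Lambda^\xi(|f|)<\infty$. For $f\in\mathcal D$ both vectors lie in $\ell^1$, and
\begin{equation}\label{rules}
Pv_f=v_{f\circ\theta},\qquad V_bPv_f=v_{1_{\{\chi_0=b\}}\cdot f\circ\theta}.
\end{equation}
The same identities hold for $\eta$.

If $f$ depends on the first $r$ signals and $g\in\mathcal D$, reversing the first $r$ steps gives
\[ \sum_x(Pv_f)(x)\,v_g(x)=\Lambda^\xi\big(f(\chi_{r-1},\dots,\chi_0)\,g(\theta^r\chi)\big). \]
By Step 1, $\sum_x(Pv'_f)(x)v'_g(x)=c_0\sum_x(Pv_f)(x)v_g(x)$. Both sides are integrals of $f$ against finite signed measures, so the identity extends to all bounded $f$. Replacing $g$ by $g\circ\theta$, we get $\langle Pv'_f,Pv'_g\rangle=c_0\langle Pv_f,Pv_g\rangle$ for $f,g\in\mathcal D$.

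Let $\mathcal K$ be the closure of $\{v_f:f\in\mathcal D\}$. It is nonzero and invariant under the injective self-adjoint operator $P$, so the vectors $Pv_f$ are dense in it. Hence $\mathcal WPv_f=Pv'_f$ defines a nonzero bounded operator $\mathcal W:\mathcal K\to\ell^2(\Z)$. By \eqref{rules} it commutes with $P$, and then $\mathcal Wv_f=v'_f$ because $P$ is injective. By \eqref{rules} again, $\mathcal K$ is invariant under $V_b$, and $\mathcal WV_b=V'_b\mathcal W$.

Extend $\mathcal W$ by zero on $\mathcal K^\perp$, and complexify. Since $P$ and $V_b$ are self-adjoint, the relations $\mathcal WP=P\mathcal W$ and $\mathcal WV_b=V'_b\mathcal W$ persist. Let $w(x,y)=(\mathcal W\delta_y)(x)$, where $\delta_y$ is the unit vector at $y$. By (H2),
\begin{equation}\label{support}
w(x,y)\ne0\quad\Longrightarrow\quad\eta(x)=\xi(y).
\end{equation}

\medskip\noindent{\it Step 3. $w(x,y)=\alpha(x-y)+\beta(x+y)$ for some $\alpha,\beta\in\ell^2(\Z)$.}

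Identify $\ell^2(\Z)$ with $L^2(\R/2\pi\Z)$ by $\delta_y\mapsto e^{iy\vartheta}$, so that $P$ is multiplication by $\varphi$. Remove from the circle the finitely many points at which $\varphi$ takes a critical value. Each remaining arc is mapped by $\varphi$ diffeomorphically onto an interval, and two of these intervals are equal or disjoint. For each ordered pair $j=(O,O')$ of arcs with the same image, let $\psi_j:O\to O'$ be the analytic diffeomorphism with $\varphi\circ\psi_j=\varphi$. Put $a_j=1_O\cdot\mathcal W1_{O'}\in L^2$.

The operator $\mathcal W$ commutes with all bounded Borel functions of $\varphi$. A bounded function supported on $O'$ is such a function times $1_{O'}$. It follows that
\[ \mathcal W\delta_y=\sum_ja_j\,e^{iy\psi_j}. \]

We need one fact about $\varphi$. If $\varphi(r\vartheta+r')=\varphi(\vartheta)$ on an interval, then this holds on $\R$. Comparing the highest frequencies gives $r=\pm1$. Also $\varphi(r')=1$, so $r'\in2\pi\Z$ by (H1). In particular, if $j\ne j'$ have the same arc $O$, then the analytic function $\psi_j-\psi_{j'}$ is not constant.

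Fix $d\ge1$ and $s\in\R$. Since $\xi$ is asymmetric, there are arbitrarily large $y$ with $\xi(y)\ne\xi(y+d)$. For these $y$ the sequences $w(\cdot,y)$ and $w(\cdot,y+d)$ have disjoint supports, by \eqref{support}. Multiplication by $e^{isx/y}$ corresponds to translation by $s/y$ on the circle. Therefore
\begin{equation}\label{disjoint}
\int(\mathcal W\delta_{y+d})(\vartheta+s/y)\,\overline{(\mathcal W\delta_y)(\vartheta)}\,d\vartheta=0 .
\end{equation}
By the continuity of translations in $L^2$ and by dominated convergence, the first factor differs from $\sum_ja_je^{iy\psi_j}e^{id\psi_j+is\psi_j'}$ by a function that tends to $0$ in $L^2$ as $y\to\infty$. In \eqref{disjoint}, the cross terms $j\ne j'$ either vanish or tend to $0$ by the Riemann--Lebesgue lemma. We conclude that
\[ \sum_j\int|a_j|^2\,e^{id\psi_j+is\psi_j'}\,d\vartheta=0\qquad\text{for all }d\ge1,\ s\in\R . \]
By conjugation this also holds for $d\le-1$.

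Let $\pi$ be the sum over $j$ of the images of $|a_j|^2d\vartheta$ under $(\psi_j,\psi_j')$. It is a finite measure on $(\R/2\pi\Z)\times\R$. The last identity says that $\pi$ is the product of Lebesgue measure with a measure $\pi_2$ on $\R$. Since $\pi$ is carried by finitely many graphs over the circle, $\pi_2$ has finite support. So if $a_j\ne0$, the analytic function $\psi_j'$ takes one value on a set of positive measure, and $\psi_j$ is affine. By the fact above, $\psi_j(\vartheta)=\pm\vartheta$. Thus $\mathcal W\delta_y=a_+e^{iy\vartheta}+a_-e^{-iy\vartheta}$ with $a_\pm\in L^2$. Take for $\alpha,\beta$ the Fourier coefficients of $a_+,a_-$.

\medskip\noindent{\it Step 4. Conclusion.}

If $\alpha(d)\ne0$, then $w(y+d,y)=\alpha(d)+\beta(2y+d)\ne0$ for all but finitely many $y$. For these $y$ we have $\eta(y+d)=\xi(y)$, by \eqref{support}. Similarly, if $\beta(e)\ne0$, then $\eta(e-y)=\xi(y)$ for all but finitely many $y$.

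If two of the numbers $\alpha(d),\beta(e)$ were nonzero, then $\xi$ would be invariant off a finite set under a nontrivial isometry. This is impossible because $\xi$ is asymmetric. Since $\mathcal W\ne0$, exactly one of them is nonzero. Then there is an isometry $\iota$ with $w(\iota(y),y)\ne0$ for all $y$, and \eqref{support} gives $\xi=\eta\circ\iota$.
\hfill$\square$

\section{Proof of Theorem \ref{T4}}
Let $\mu$ be non-atomic and ergodic. By Lemma \ref{asym}, almost every scenery is asymmetric.

Suppose first that some map $\Phi$ reconstructs $\mu$. Let $H^{(M)}(\xi)$ be the set of $\chi$ such that $\Phi(\chi)=\xi\circ\iota$ for an isometry $\iota$ with $|\iota(0)|\le M$. For asymmetric $\xi$, at most one isometry satisfies $\Phi(\chi)=\xi\circ\iota$. So a given $\chi$ lies in $H^{(M)}(\sigma^x\xi)$ for at most $2M+1$ values of $x$. Summing \eqref{transport} over $x$, we find that $\Lambda^\xi(H^{(M)}(\xi))<\infty$ almost surely. These sets together carry $Q^\xi_0$. So $\xi$ is almost surely self-locating, by Lemma \ref{loc}(a).

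Suppose now that almost every scenery is self-locating. The rest of the proof has three steps.

\medskip\noindent{\it Step 1. Definition of $\Phi$.}

For a record $\chi$ let $\operatorname{fr}(\cdot)$ denote the limiting frequency of a word in $\chi$. Define a probability measure $\Pi(\chi)$ on sequences of signals by giving the cylinder $[b_1\dots b_r]$ the mass
\[ \lim_{k\to\infty}\frac{\operatorname{fr}(b_r\dots b_1\chi_0\dots\chi_k)}{\operatorname{fr}(\chi_0\dots\chi_k)}, \]
whenever all these quantities exist. Let $\mathcal R$ be the set of pairs $(\chi,\xi)$ such that $\Pi(\chi)$ is defined, $\xi$ is self-locating and asymmetric, and $\Pi(\chi)\ll\Lambda^\xi$. This set is Borel. Indeed, self-location is a Borel property by Lemma \ref{loc}(b), and absolute continuity with respect to the finite measure $\sum_x2^{-|x|}Q^\xi_x$ is a Borel relation.

If $(\chi,\xi)$ and $(\chi,\eta)$ lie in $\mathcal R$, then $\Lambda^\xi$ and $\Lambda^\eta$ are not singular. By Theorem \ref{T3}, $\xi$ and $\eta$ are equivalent. So the section of $\mathcal R$ over each $\chi$ is countable. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kec}, a Borel set with countable sections has a Borel projection and a Borel selector. Let $\Phi$ be such a selector, extended by a constant. It does not depend on $\mu$.

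Let $\xi$ have law $\mu$, and take an independent two-sided walk with $S_0=0$. The process $(\sigma^{S_k}\xi,\chi_k)_{k\in\Z}$ is stationary, and it is ergodic by Kakutani's random ergodic theorem. By the ergodic theorem and martingale convergence, $\Pi(\check\chi)$ is the conditional law of $(\chi_1,\chi_2,\dots)$ given $\check\chi$. The pair $(\xi,\check\chi)$ has law $\mu(d\xi)Q^\xi_0(d\chi)$. So it suffices to prove that
\begin{equation}\label{ac}
\Pi(\check\chi)\ll\Lambda^\xi\quad\text{almost surely.}
\end{equation}

\medskip\noindent{\it Step 2. The posterior of the position is tight.}

Fix $k\ge1$. Write $\chi[0,k]=(\chi_0,\dots,\chi_k)$ and $\chi^k=(\chi_k,\chi_{k-1},\dots)$. Let $S'_k$ be a sample from the conditional law of $S_k$ given $\xi$ and $\chi[0,k]$, conditionally independent of everything else. Given $\xi$, the signals at negative times are independent of $(S_k,\chi[0,k])$. So $(\xi,\chi^k,S'_k)$ and $(\xi,\chi^k,S_k)$ have the same law.

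Put $\zeta=\sigma^{S_k}\xi$ and $D_k=S'_k-S_k$. Then both $(\zeta,\chi^k)$ and $(\sigma^{D_k}\zeta,\chi^k)$ have the law of $(\xi,\check\chi)$. We distinguish whether or not $\chi^k\in H_a(\sigma^{D_k}\zeta)$, and use \eqref{transport}. This gives
\[ \PP(|D_k|>M)\le\PP\big(\check\chi\notin H_a(\xi)\big)+\sum_{|x|>M}\int Q^\xi_x(H_a(\xi))\,d\mu(\xi). \]
By Lemma \ref{loc}(b), the first term is small when $a$ is small, and the second is the tail of a convergent series. Hence
\[ \epsilon_M:=\sup_k\PP(|D_k|>M)\to0\qquad\text{as }M\to\infty . \]

\medskip\noindent{\it Step 3. Knowing the scenery does not improve prediction.}

The mutual information between $\xi$ and $\chi[0,k]$ is at most their conditional mutual information given the walk, since $\xi$ and the walk are independent. The latter is at most $\log q$ times the mean number of visited sites, so it is $O(\sqrt k)$. Fix $r\ge1$. By the chain rule, there is a sequence of multiples $k$ of $r$, tending to infinity, along which
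\[ I\big(\xi;(\chi_{k+1},\dots,\chi_{k+r})\,\big|\,\chi[0,k]\big)\to0 . \]
Let $\rho_k$ be the conditional law of $(\chi_{k+1},\dots,\chi_{k+r})$ given $\xi$ and $\chi[0,k]$. By Pinsker's inequality, along this sequence $\rho_k$ is close in mean to the conditional law given $\chi[0,k]$ alone. By stationarity and martingale convergence, the latter is close in mean to the marginal of $\Pi(\chi^k)$ on the first $r$ signals.

Put $\widetilde Q^\xi_x=\sum_zp(z-x)Q^\xi_z$, and let $\mathcal Q_M(\xi)$ be the convex hull of the $\widetilde Q^\xi_x$ with $|x|\le M$. Let $d_r$ denote the $\ell^1$ distance between marginals on the first $r$ signals. The measure $\rho_k$ is the marginal of
\[ \sum_x\PP\big(D_k=x\mid\xi,S_k,\chi[0,k]\big)\,\widetilde Q^\zeta_x . \]
Its mean $d_r$-distance from $\mathcal Q_M(\zeta)$ is therefore at most $2\epsilon_M$. Since $(\zeta,\chi^k)$ has the law of $(\xi,\check\chi)$ for every $k$, we obtain
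\[ \E\,d_r\big(\Pi(\check\chi),\mathcal Q_M(\xi)\big)\le2\epsilon_M . \]

As $r\to\infty$, the distance increases to the total variation distance from $\Pi(\check\chi)$ to $\mathcal Q_M(\xi)$, because the weights of the convex combinations range over a compact simplex. Now let $M\to\infty$. We see that $\Pi(\check\chi)$ is almost surely a limit in total variation of measures that are absolutely continuous with respect to $\Lambda^\xi$. This proves \eqref{ac} and the theorem.
\hfill$\square$

\medskip
\noindent{\bf Proof of Proposition \ref{fib}.}
Write $\langle u\rangle=\dist(u,\Z)$, and recall that $\langle j\alpha_0\rangle\ge c/|j|$ for $j\ne0$. For small $a>0$ and any $k\ge1$, the arcs $\{z:\langle z+j\alpha_0\rangle\le a/(2k)\}$, $k\le j<2k$, are disjoint and have total length $a$. So the set of $z$ with $\liminf_{j\to\infty}j\langle z+j\alpha_0\rangle\le a$ has positive measure. It is invariant under the rotation, so it has full measure. Hence for almost every $z$ there is a sequence of $j\to\infty$ along which $e_j=\langle z+j\alpha_0\rangle$ satisfies $je_j\to0$.

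If $\xi(j+y)\ne\xi(j-y)$, then $y\alpha_0$ is within $e_j$ of $\pm\alpha_0/2$ modulo $1$. Then $\langle(2y\mp1)\alpha_0\rangle\le2e_j$, so $|y|\ge c/e_j$. Thus $\xi$ is symmetric about $j$ on a radius much larger than $j$.

Couple the walk $S$ from $0$ with the walk $2j-S$ from $2j$ until they meet at $j$, and let them move together afterwards. By (W1) and (W3), they meet before leaving the symmetric interval with probability tending to $1$. On that event they see the same colours at all times. So $\|Q^\xi_0-Q^\xi_{2j}\|\to0$ along the sequence. Every set of positive $Q^\xi_0$-measure therefore has infinite $\Lambda^\xi$-measure.
\hfill$\square$

\appendix

\section{Proof of Basic Lemmas}
By (H1), for $|\vartheta|\le\pi$ we have
\begin{equation}\label{phi}
|\varphi(\vartheta)|\le\exp\big(-c\dist(\vartheta,\pi\Z)^2\big),\qquad1-\varphi(\vartheta)\ge c\vartheta^2 .
\end{equation}

\noindent{\bf Proof of Lemma \ref{walk}.}
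(W1) is Hoeffding's maximal inequality. (W2) follows from \eqref{phi} by Fourier inversion on $\Z$ and on $\Z/k\Z$; the latter gives the bound $C(1/k+1/\sqrt s)$. (W4) consists of the standard difference estimate and the local limit theorem \cite[Sections 2.3 and 2.4]{LL}. When the period is $2$, they are applied to the aperiodic walk $(S_{2i}-S_0)/2$.

For (W3) let $G_s(x)=\sum_{0\le i\le s}p_i(x)$, and let $v$ be the probability that the walk from $x$ does not visit $0$ by time $s$. Then $G_s(x)\le(1-v)G_s(0)$. By \eqref{phi},
\[ vG_s(0)\le G_s(0)-G_s(x)=\frac1{2\pi}\int_{-\pi}^\pi(1-\cos x\vartheta)\frac{1-\varphi^{s+1}}{1-\varphi}\,d\vartheta\le C|x| . \]
The local limit theorem gives $G_s(0)\ge c\sqrt s$.
\hfill$\square$

\medskip
\noindent{\bf Proof of Lemma \ref{rank}.}
We treat the two parity classes of $J$ separately. Fix $y_0\in J$, and let $y\in J$ have the same parity. Let $\vartheta'\in[-\pi/2,\pi/2)$ be the residue of $\vartheta$ modulo $\pi$. Then
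\[ p_t(z-y)=\frac1{2\pi}\int_{-\pi}^\pi\varphi(\vartheta)^t\,e^{-i\vartheta(z-y_0)}\,e^{i\vartheta'(y-y_0)}\,d\vartheta . \]
By \eqref{phi}, the region $|\vartheta'|>L/\sqrt t$ contributes at most $e^{-cL^2}$. On the remaining region $|\vartheta'(y-y_0)|\le3L^4$. There we replace the last exponential by the first $r=\lceil L^5\rceil$ terms of its Taylor series. The error is at most $(3L^4)^r/r!$, which is negligible. Taking real parts, we find functions $e_0,\dots,e_{r-1}$ with
\[ p_t(z-y)=\sum_{i<r}(y-y_0)^ie_i(z)+\negl \]
uniformly in $y$ and $z$. Set $e_i(z)=0$ when $z$ is farther than $Rt$ from $J$. Only polynomially many $z$ remain, so the error is negligible in $\ell^1$.
\hfill$\square$

\medskip
\noindent{\bf Proof of Lemma \ref{loc}.}
(a) Let $H$ be the given union. From every starting point the walk visits $0$. So $\bigcup_{i\ge0}\theta^{-i}H$ carries every $Q^\xi_x$. Since $\Lambda^\xi$ is $\theta$-invariant, this set is a countable union of sets of finite measure.

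(b) Put $\Lambda^\xi_M=\sum_{|x|\le M}Q^\xi_x$ and
\[ f_M(\xi,\chi)=\limsup_{r\to\infty}\frac{Q^\xi_0[\chi_0\dots\chi_r]}{\Lambda^\xi_M[\chi_0\dots\chi_r]},\qquad\text{with }0/0=0 . \]
This is a jointly Borel version of $dQ^\xi_0/d\Lambda^\xi_M$. Let $H_a(\xi)$ be the set where $f_M(\xi,\cdot)\ge a$ for all $M$. Then $\Lambda^\xi_M(H_a(\xi))\le1/a$ for all $M$, so $\Lambda^\xi(H_a(\xi))\le1/a$. If $\Lambda^\xi$ is $\sigma$-finite, then $f_M\ge dQ^\xi_0/d\Lambda^\xi>0$ almost everywhere for $Q^\xi_0$. Hence $Q^\xi_0(H_a(\xi))\to1$ as $a\to0$. The converse follows from (a).
\hfill$\square$

\medskip
\noindent{\bf Proof of Lemma \ref{asym}.}
Suppose that $(\xi(x))_{x\ge0}$ is eventually $d$-periodic with positive probability. By the ergodic theorem $\mu(\xi(0)\ne\xi(d))=0$. Then $\mu$ is carried by a finite set, which is impossible.

Let $\mathcal A_e$ be the event that $\xi(e-x)=\xi(x)$ for all but finitely many $x$. A scenery that lies in two of these events is eventually periodic. So the events are almost surely disjoint. By stationarity $\mu(\mathcal A_{e+2})=\mu(\mathcal A_e)$, and hence all of them are null.
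\hfill$\square$

\end{document}
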